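# Finite fractionality of multiflows is at most four

Claude

*Autonomous unpublished manuscript*

**Abstract.** A weighted maximum multiflow problem has optimal solutions of bounded denominator exactly when the tight span of its weight has dimension at most two. The best general bounds were Hirai's: denominator 24, and 12 for Eulerian graphs. We prove the sharp bounds 4 and 2. One consequence is Karzanov's half-integrality conjecture for the demand graph K₃+K₃.

## 1. Introduction

Let G be an undirected graph with nonnegative integer capacities and terminal set S. Let μ be a symmetric, nonnegative, rational weight on S×S with zero diagonal. A *multiflow* assigns nonnegative weights to paths between terminals, within the capacities. The *μ-problem* is to maximize its value, where a unit of flow between s and t is worth μ(s,t).

The *fractionality* of μ is the least k such that every G has a 1/k-integral optimum. The graph is *Eulerian* if the total capacity at every node is even. The *tight span* T_μ is the set of minimal elements of {p ∈ ℝ₊^S : p(s)+p(t) ≥ μ(s,t) for all s,t}.

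### Previous results

- If dim T_μ ≥ 3, the fractionality is infinite. This is due to Karzanov for 0/1 weights and metrics [K89, K98], and to Hirai in general [H09].
- If dim T_μ ≤ 2, Eulerian graphs have 1/12-integral optima, so the fractionality is at most 24 (Hirai [H14]). Karzanov [K89] had conjectured the bound 4 for 0/1 weights.
- Karzanov [K91] also conjectured that feasible Eulerian instances with demand graph K₃+K₃ have half-integral solutions; see the problem list in [S]. Hirai [H12] proved 1/12-integrality.

Vanetik [V] announced the sharp bounds for 0/1 weights and for certain associated metrics with values 0, ½, 1. That statement would also give Corollary 2 below, but it does not cover general weights. We assume no result from [V]. In particular, its reduction to denominator 4 by doubling edges does not account for odd denominators.

### New results

**Theorem 1.** Let dim T_μ ≤ 2.

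1. Every Eulerian graph has a half-integral optimal multiflow. If μ is a metric, evenness is needed only at non-terminal nodes.
2. Every graph with integer capacities has a quarter-integral optimal multiflow.

**Corollary 2.** Consider a multiflow feasibility problem whose demand graph consists of two disjoint triangles. Suppose the capacities and demands are integers whose total at each node is even. If the problem is feasible, it has a half-integral solution.

Both constants in Theorem 1 are best possible, since the 0/1 weight of K₂+K₃ has fractionality 4 [L].

### Method

The starting idea comes from [V]: split a node even when this loses the smallest possible amount, solve the smaller instance, and recover the loss by exchanging half-weight paths. The "3/2-operation" of [V] reappears in §5.3.

To make the repair possible, we keep two copies of the graph and compensate for the loss differently in each. Each copy forbids at most one of the three splits of a suitable node, so the two copies can continue to be split together.

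Potentials and their local moves come from Karzanov and Hirai. Lemma 2 is a version of their splitting arguments, and the configuration in Lemma 6 corresponds to Hirai's tri-fixed nodes [H12, H14].

## 2. Known facts

### Frames

A *frame* is a finite connected bipartite graph K with no isometric cycle longer than 4, oriented so that opposite edges of each 4-cycle are parallel. Its edges are called *legs*. Its maximal subgraphs K_{2,m}, m ≥ 2, are *folders*. The orientation makes each folder a lattice of height two. Its bottom and top are its *apexes*, and its other m vertices are its *sides*.

A *cell* is a vertex, leg or folder, of rank 0, 1 or 2 respectively. Each cell x is an interval [x⁻,x⁺], and its subintervals are cells. Let Γ be the covering graph of the inclusion order on cells. Write d for distance in Γ and d_K for distance in K. A sequence of cells is *geodesic* if its consecutive distances add up to the distance between its ends.

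We use the following facts from [H16]; see also [H18].

**(F1)** We have d(x,y) = d_K(x⁻,y⁻) + d_K(x⁺,y⁺). The graph Γ is modular, so c,x,c′ is geodesic if and only if no neighbour of x is closer to both c and c′.

**(F2)** Every vertex c has a *gate* in each folder p: a vertex g of p with d(x,c) = d(x,g)+d(g,c) for all cells x ⊆ p.

Likewise, for each vertex o there is a cell λ_o(c) ∋ o, the *label* of c, with d(x,c) = d(x,λ_o(c)) + d(λ_o(c),c) for all cells x ∋ o. For cells containing o,

d(x,y) = rk x + rk y − 2 rk(x∩y).

Two legs at o lie in at most one folder. Three legs at o that pairwise lie in folders lie in one folder.

**(F3)** For any cells x and y, the function d_K is submodular on the lattice x×y.

### Regions

A *region* is a normal set in the sense of [H11]. Geometrically, it is a convex subcomplex whose boundary consists of diagonals joining apexes. A single vertex is a region. We identify a region R with the set of cells whose centres it contains. Convexity and the boundary condition give:

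**(R1)** A cell x is in R if and only if x⁻,x⁺ ∈ R. The vertices of R in any cell form a sublattice.

**(R2)** A folder containing a leg of R is in R.

**(R3)** A leg outside R lies in at most one folder of R.

### Networks and potentials

A *network* is a loopless multigraph with unit capacities. Its *terminals* have degree 1, and each has a single vertex as its region. Its *inner nodes* have degree 2 or 4. Some inner nodes of degree 2 may be *outlets*, each with an arbitrary region.

Flow travels on trails between terminals or outlets. A trail between regions R and R′ is *worth* d(R,R′).

A *potential* ρ puts each node at a cell, with terminals and outlets in their regions. An edge uv then has length d(ρ(u),ρ(v)), and cost(ρ) is the total length. Every cost is even, because inner degrees are even and Γ is bipartite by rank parity.

A multiflow *fits* ρ if its value equals cost(ρ). Equivalently, every trail has length equal to its worth, and every edge of positive length is saturated. Such a multiflow is optimal and fits every potential of the same cost.

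Call ρ *up-optimal* if it has least cost among potentials π ⊇ ρ, where inclusion is nodewise. Define *down-optimal* using π ⊆ ρ.

The next facts are from [H11, H14]. The first two hold for arbitrary degrees and nonnegative capacities.

**(F4)** The maximum multiflow value equals the minimum cost of a potential.

**(F5)** A potential that is up-optimal and down-optimal is optimal. This is the forward/backward neighbour criterion, applied to the subdivision Γ.

**(F6)** If dim T_μ ≤ 2, there are a frame and regions R_s such that d(R_s,R_t) is a fixed positive multiple of μ(s,t). For a metric, the regions can be single vertices [K98].

Hirai also permits folders with one side. We add a second side to each such folder, which changes no existing distance or region.

## 3. Downward moves

On vertex-valued potentials, put f = cost/2. The parity of f is constant, and cost(π) = f(π⁻)+f(π⁺) for every potential π.

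The vertex-valued potentials contained in ρ form a lattice [ρ⁻,ρ⁺], on which f is submodular by (F3) and (R1). The potential ρ is down-optimal exactly when both ρ⁻ and ρ⁺ minimize f on this lattice.

**Lemma 1.** Let ρ be down-optimal, and let π ⊇ ρ have the same cost. If no potential between ρ and π is cheaper, then π is down-optimal.

*Proof.* Put m = f(ρ⁻) = f(ρ⁺). Applying the hypothesis to [ρ⁻,x] and [x,ρ⁺] gives f ≥ m on [ρ⁺,π⁺] and on [π⁻,ρ⁻]. Hence f(π⁻) = f(π⁺) = m.

For x ∈ [π⁻,π⁺], two applications of submodularity give

f(x) ≥ f(x∧ρ⁺) ≥ f((x∧ρ⁺)∨ρ⁻) ≥ m. ∎

A *split* of a degree-4 node y replaces it by two degree-2 nodes y′ and y″. There are three splits, written 12|34, 13|24 and 14|23. A potential extends to the split network by putting both new nodes where y was.

**Lemma 2.** Let ρ be down-optimal. The number of splits of y that preserve down-optimality is three if ρ(y) is a vertex, at least two if it is a leg, and at least one if it is a folder.

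*Proof.* The vertex case is immediate. Otherwise, write 0 and 1 for the bottom and top of ρ(y).

Detach the four edge-ends at y and put them at vertices r₁,…,r₄ of ρ(y). Let F(r) be the minimum of f − f(ρ⁻) as the other nodes range within their cells. Then F is submodular, F(0,0,0,0) = F(1,1,1,1) = 0, and

F(r) + Σᵢ d_K(rᵢ,v) ≥ 0 for every vertex v of ρ(y). (1)

The left side is even. The split 12|34 fails exactly when F(p,p,q,q) ≤ −2 for some p ≠ q. Call {p,q} a *type* of that failure.

Two splits cannot both fail with type {0,1}. After renumbering, their vectors would be (1,1,0,0) and (1,0,1,0). By (1), the meet and join each have F ≥ −1, contradicting submodularity. This proves the leg case.

Now let ρ(y) be a folder. Suppose some minimizer z of f on [ρ⁻,ρ⁺] puts y at a side. By submodularity, a failing split already fails on [ρ⁻,z] or on [z,ρ⁺]. In each interval y has two possible values, so each excludes at most one split.

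We may therefore assume that the left side of (1) is at least 2 whenever v is a side. Each failure type is then {0,1} or a pair of sides.

Consider two splits failing with pairs of sides that have k elements in common. The meet of their vectors has k entries different from 0, and the join has k entries different from 1. Thus −4 ≥ −2k, and the two pairs coincide.

Suppose all three splits fail. After renumbering, two of them have vectors (a,a,b,b) and (a,b,a,b), with a and b sides. Submodularity and (1) give

F(a,0,0,b) = F(a,1,1,b) = −2.

The third split has one of four vectors. In each row below, the first two F-values sum to at most −4, while the last two sum to at least −2.

| Third vector | Compared with | Meet | Join |
|---|---|---|---|
| (1,0,0,1) | (a,1,1,b) | (a,0,0,b) | (1,1,1,1) |
| (0,1,1,0) | (a,0,0,b) | (0,0,0,0) | (a,1,1,b) |
| (a,b,b,a) | (a,0,0,b) | (a,0,0,0) | (a,b,b,1) |
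| (b,a,a,b) | (a,0,0,b) | (0,0,0,b) | (1,a,a,b) |

For the last two joins, use the strengthened form of (1) with v = b and v = a respectively. Every row contradicts submodularity. ∎

## 4. Two-layer states

An inner node is *active* if it is not at a folder. All other nodes are inactive.

A *state* consists of two networks N₁ and N₂, called *layers*, a potential ρ on each, and a set of *markers*. We require the following.

**(S1)** The layers have the same active nodes, with the same cells and regions. Their edges at active nodes correspond bijectively. For corresponding edges, the other ends are the same active node, or are inactive nodes at the same cell.

Consequently, for π ⊇ ρ, the difference δ(π) = cost(π) − cost(ρ) is the same in both layers.

**(S2)** We have δ ≥ 0.

**(S3)** A marker is a triple (w,o,i), where w is a degree-2 node at a leg, o is an end of that leg, and i ∈ {1,2}. Distinct markers are at distinct legs. The *loaded layer* i is Nᵢ with two terminals at o joined to w for each marker (w,o,i). Both loaded layers are down-optimal.

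Markers and outlets will never occur together.

To *complete* a marker at a leg ℓ, choose a folder a ⊃ ℓ and a vertex r of a that is adjacent to o and outside ℓ. Move one of the marker's two terminals from o to r. On cells contained in ℓ, we have d(r,·) = d(o,·)+2, so down-optimality is preserved. Also, d(o,·)+d(r,·) equals 4 at both ℓ and a.

A *solution* of a state consists of a completion of all markers and an integer multiflow satisfying two conditions:

- It fits ρ in the union of the two completed layers, with corresponding active nodes identified and all edges kept distinct.
- For each marker, the trail from its terminal at o ends at a vertex c with λ_o(c) = a, the chosen folder.

We will prove that every state has a solution. Note that Lemma 2 always allows us to split the degree-4 nodes at folders, separately in each layer.

### Stability

Call a state *stable* if δ(π) ≥ 2 for every π ⊋ ρ.

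Suppose instead that δ(π) = 0 for some π ⊋ ρ. Complete each marker that π moves to a folder, using that folder. Then remove its marker status and treat its two terminals as ordinary terminals. By Lemma 1, we obtain a state with potential π.

A solution of the new state fits both π and ρ, so it solves the old state. Indeed, for a completed marker, the sequence o,a,c is geodesic, which gives λ_o(c) = a. We may therefore always assume stability.

**Lemma 3.** A stable state with a marker has an active degree-4 node at a leg.

*Proof.* Let (w,o,i) be a marker at ℓ. Let X be the component containing w among the nodes at ℓ. Suppose all nodes of X have degree 2 in the unloaded layers.

Moving X to o saves 2 on the marker's edges. Hence X is not a cycle, and two edges leave it, toward cells x₁,x₂ ≠ ℓ.

No folder above ℓ is closer than ℓ to either xⱼ, since moving X there would contradict stability. So, for each j, an end of ℓ is closer to xⱼ. These two ends differ, by down-optimality of the other loaded layer.

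Moving X to o therefore does not increase the total length of the two leaving edges. It lowers the cost of loaded layer i, a contradiction. ∎

### Compensating for a loss

Suppose we make the same modification in both layers: either split an active node, or remove the region constraint from an active outlet. Assume that down-optimality is preserved, but the new function δ′ has minimum −2. Choose an inclusion-minimal π ⊇ ρ with δ′(π) = −2.

In each layer, choose one unmarked degree-2 node w and join two terminals to it, according to the following table. The layers may use different nodes.

| | ρ(w) | π(w) | New terminals |
|---|---|---|---|
| (A) | leg oo′ | folder | o and o′ |
| (B) | vertex o | leg | o and o, as a marker |
| (C) | vertex o | folder p | o and any vertex r of p adjacent to o |

Treat old markers that π moves to folders as in the stability reduction.

**Lemma 4.** The result is a state with potential π. Each of its solutions also fits ρ.

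*Proof.* In each row, the total length of the two new edges is constant on cells contained in ρ(w). It is no smaller on cells between ρ(w) and π(w), and it is larger by exactly 2 at π(w).

Thus ρ and π have equal cost. By minimality of π, no potential between them is cheaper, so Lemma 1 gives down-optimality. Condition (S2) holds because π minimizes δ′. Condition (S1) holds because new ordinary terminals are attached only to inactive nodes. In our applications, new markers will be at distinct legs. ∎

Suppose a layer has no degree-4 node at a folder. A *chain* is a component of the nodes at one folder p. Unless it is a cycle, two edges leave it. For a leaving edge whose other end is at x, choose a leg m ⊂ p with d(m,x) < d(p,x), and call m its *direction*. If r is a vertex of p outside m, exactly one end of m is at distance 4 from r. Denote that end by r\*.

**Lemma 5.** Suppose there are no outlets, and a layer uses (B) or (C). After splitting its degree-4 nodes at folders, we can specify a leg ℓ ∋ o, called its *colour*, with the following property. In every solution, the trails from its two new terminals end at vertices c₁ and c₂ such that

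λ_o(c₁) is a folder containing ℓ, and ℓ ⊆ λ_o(c₂) ≠ λ_o(c₁). (2)

In case (B), ℓ = π(w). In case (C), λ_o(c₁) = p and ℓ differs from the leg or. Thus any prescribed leg of p at o can be avoided by the choice of r.

*Proof.* Let c₁ and c₂ be the ends of the trails from o and r respectively.

In case (B), the assertion about c₁ is part of the definition of a solution. The sequence r,o,ℓ,c₂ is geodesic. Hence λ_o(c₂) contains ℓ but not the leg or, which proves (2).

In case (C), the sequence o,p,c₁ is geodesic, so λ_o(c₁) = p. The trail from r follows its chain and leaves it in a fixed direction m. We have r ∉ m, since otherwise moving the chain to m would lower the cost.

The sequence r,p,m,c₂ is geodesic, so the gate of c₂ in p is r\*. Since o is adjacent to both r and r\*, the sequence r,o,r\*,c₂ is geodesic. Take ℓ to be the leg or\*. ∎

## 5. States without outlets

**Proposition A.** Every state without outlets has a solution.

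We use induction on the number of active degree-4 nodes, and assume stability.

If there are no such nodes, Lemma 3 shows that there are no markers. Split all remaining degree-4 nodes by Lemma 2. Each layer is now a disjoint union of paths and cycles, and ρ is optimal by (F5). Its paths are geodesic and its cycles have length zero. The paths form a solution.

For a split σ of an active node y, let δ_σ be the resulting cost difference. Call π ⊇ ρ *violated* if δ_σ(π) < 0. Put p = π(y′) and q = π(y″).

For violated π, we have p ≠ q. Merge y′ and y″ at one of p,q that differs from ρ(y). This adds at most 2d(p,q) to the cost. Stability and parity therefore give

2 ≤ −δ_σ(π) ≤ 2d(p,q) − 2. (3)

### 5.1. A node at a leg

Suppose a degree-4 node y is at a leg ℓ = oo′. By Lemma 2, some split σ preserves down-optimality in both loaded layers. If δ_σ ≥ 0, split y and apply induction.

Otherwise, (3) shows that min δ_σ = −2. It also shows that every violated potential puts y′ and y″ at distinct folders above ℓ. Choose a minimal violated π, with folders p and q. Apply (A) at y′ in layer 1 and at y″ in layer 2, and solve the new state by induction.

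No trail joins two new terminals, since its π-length would be at least 4 and its worth at most 2.

Let c be the end of the trail starting at o through y′. Let c′ be the end of the trail starting at o′ through y″. Then λ_o(c) = p and λ_{o′}(c′) = q. By (F1), the distance from ℓ to a vertex is the average of the distances from its ends. It follows that:

- the neighbours of ℓ closer to c are exactly p and o′;
- the neighbours of ℓ closer to c′ are exactly q and o.

Thus c,ℓ,c′ is geodesic. Delete the two new edges and join these trails at y. Do the same with the other two trails.

The resulting multiflow fits ρ. Each deleted endpoint lies on a geodesic between the ends of the joined trail. Hence the label condition for every old marker is preserved, and we have a solution.

### 5.2. A node at a vertex: exchanging two pairs

We may now assume that no degree-4 node is at a leg. There are no markers, by Lemma 3. Choose a degree-4 node y at a vertex o, and write λ = λ_o. If some δ_σ is nonnegative, split y and apply induction. So assume every split has a violated potential.

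Call c and c′ *opposite* if c,o,c′ is geodesic. Equivalently, λ(c)∩λ(c′) = {o}. We need two observations about distinct legs ℓ and ℓ′ at o.

**(O1)** If they lie in a folder a, then cells x ⊇ ℓ and x′ ⊇ ℓ′, both different from a, meet only in o.

Indeed, by (F2), a common leg would force x = a or x′ = a.

**(O2)** If they lie in no common folder, each cell x ⊇ ℓ shares a leg with at most one cell x′ ⊇ ℓ′.

Indeed, a shared leg determines x′. Two different shared legs would, by (F2), force ℓ′ ⊆ x.

Consider the following condition:

**(∗)** Some split has min δ_σ = −2 and a minimal violated potential π for which no cell contains both p and q.

Suppose (∗) holds. Apply (B) or (C) at y′ in layer 1 and at y″ in layer 2. We can choose colours ℓ and ℓ′ that lie in no common cell:

- If p and q are legs, take these legs.
- Otherwise, say p is a folder. Choose the colour ℓ′ of q so that ℓ′ ⊄ p. This is automatic if q is a leg; if q is a folder, avoid p∩q. By (F2), at most one leg of p at o lies in a folder with ℓ′. Choose ℓ to avoid that leg.

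Solve the new state by induction. No trail joins two new terminals, because it would be longer under π than under ρ.

By (2), we have two trails with distinct labels containing ℓ, and two with distinct labels containing ℓ′. By (O2), the non-opposite pairs between these two sets form a matching in K_{2,2}. One of the two perfect matchings therefore consists of opposite pairs. Delete the new edges and join the trails at y according to that matching. This gives a solution.

### 5.3. A node at a vertex: the remaining case

For x ∋ o, put β(c,x) = d(c,o) − d(c,x). This depends on c only through λ(c). We have β(c,x) ≤ rk x, with equality exactly when x ⊆ λ(c). For opposite c and c′, the triangle inequality gives

β(c,x) + β(c′,x′) ≤ d(x,x′). (4)

**Lemma 6.** Suppose (∗) fails. The edges at y can be numbered so that there are folders a₂,a₃,a₄, pairwise meeting exactly in o, with the following properties. For the split σᵢ that puts edges 1 and i on y′:

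- min δ_{σᵢ} = −2;
- every violated potential puts y′ at aᵢ;
- some violated potential πᵢ puts y″ at o.

*Proof.* For each split, define

t_σ = max { −δ_σ(π)/d(π(y′),π(y″)) : π is violated }.

*Step 1: witnesses.* We claim that t_σ ≥ 1, and that some maximizer has p∩q = {o} and satisfies one of these conditions:

- one of p,q is a folder;
- p and q are distinct legs of one folder.

Call such a maximizer a *witness*.

If min δ_σ ≤ −4, then t_σ ≥ 1, since d(p,q) ≤ 4. Otherwise, the failure of (∗) gives a violated potential with p and q in one cell. By (3), it has d(p,q) = 2 and ratio 1.

If t_σ = 1, the potential just considered is a witness; in the first case it must have d(p,q) = 4. If t_σ > 1, inequality (3) forces d(p,q) ≥ 3 for every maximizer, so every maximizer is a witness.

*Step 2: tables.* Fix σ = 12|34. In layer 1, perform this split and add an edge y′y″ of capacity t_σ. By (F5), both ρ and the witness are optimal. Take an optimal fractional multiflow on simple paths. It saturates the new edge.

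For each path meeting y′ or y″, record its weight, its two endpoints, and the edges by which it first arrives and finally leaves. We obtain a *table*: a weighted collection of opposite pairs, whose two members are assigned to different edges at y. Each edge has load at most 1.

For every split τ and every π ⊇ ρ on the τ-split network,

−δ_τ(π) ≤ Σ weight · [β(c,xᵢ)+β(c′,xⱼ)]. (5)

Here the sum is over the table, c and c′ are assigned to edges i and j, and xᵢ is the position under π of the y-end of edge i.

To prove (5), sum the changes of length along the flow. Unsaturated edges had length zero under ρ. So did portions of paths between two visits to y. Paths avoiding y cannot become shorter. A portion from c to edge i becomes shorter by at most β(c,xᵢ).

Inequality (5) remains true if we re-pair the recorded endpoints into opposite pairs, keeping their edges and total weights. Say that a pair *crosses* τ if its edges lie on different sides of τ. Applying (4) and (5) to a witness shows that every such table has crossing weight at least t_τ ≥ 1.

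If that weight is 1, every crossing pair attains equality in (4) for the witness. The same equality holds for the σ-crossing pairs of the initial table, since the multiflow fits the witness.

Equality means p ⊆ λ(c) and q ⊆ λ(c′). In either situation, the crossing pairs can be re-paired arbitrarily across the split. If p or q is a folder, all labels on that side coincide. If p and q are legs of one folder, no such label equals that folder, and (O1) applies.

*Step 3: the table is a triangle.* Let f_{ij} be the weight assigned to edges i and j. Let t ≥ 1 be the initial σ-crossing weight.

Number the edges so that the σ-crossing loads at edges 1 and 3 are u and v, with u ≤ v ≤ t/2. Then

f₁₂ ≤ 1−t+u and f₃₄ ≤ 1−t+v.

Re-pair to obtain

f₁₃ = u, f₁₄ = 0, f₂₃ = v−u, f₂₄ = t−v.

The weight crossing 13|24 is now at most 2−2t+2v ≤ 2−t ≤ 1. Equality must hold throughout. Thus t = 1, v = ½, f₁₂ = u and f₃₄ = ½. Moreover, the pairs crossing 13|24 can now also be re-paired freely.

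Replace weight u of the pairs on 13 and 24 by pairs on 14 and 23. Do the same with weight u of the pairs on 12 and 34. These exchanges use disjoint collections of pairs. The weight crossing 14|23 becomes 1−2u, so u = 0.

Thus edge 1 is unused, and f₂₃ = f₂₄ = f₃₄ = ½. Every split has crossing weight 1.

*Step 4: the labels.* Take the witness for 12|34, with p on the side of edges 1 and 2. The labels at edge 3 in 23-pairs, and those at edge 4 in 24-pairs, contain q.

Exchange a small weight of edge-3 endpoints between a 23-pair and a 34-pair. Then exchange edge-4 endpoints between the new 34-pair and a 24-pair. Both exchanges are allowed, since all crossing weights remain 1. We obtain an opposite pair whose two labels contain q. Hence q = o.

It follows that p is a folder a₂, and every label at edge 2 equals a₂. Obtain a₃ and a₄ symmetrically. These three folders pairwise meet exactly in o.

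For any potential on the split 12|34, inequalities (4) and (5) now give

−δ_{σ₂}(π) ≤ β(a₂,π(y′)) ≤ 2.

Equality in the last inequality requires π(y′) = a₂. The other splits are symmetric. ∎

We can now finish Proposition A. Perform σ₂ and apply (C) at y′ in both layers. Choose different colours, and solve the new state by induction. Delete the four new edges, and cut all trails at the copies of y′ and y″.

For i = 2,3,4, move the nodes according to πᵢ. In particular, put the y-ends of both copies of edges 1 and i at aᵢ, and the other four y-ends at o. The total length falls by 4.

Only pieces joining y to a terminal can become shorter. Let Cⱼ be the multiset of terminal positions reached by such pieces from the two copies of edge j, so |Cⱼ| ≤ 2. Adding the three inequalities gives

12 ≤ Σ_{i=2}^4 Σ_{c∈Cᵢ} β(c,aᵢ) + Σ_{c∈C₁} Σ_{i=2}^4 β(c,aᵢ).

Each β(c,aᵢ) is 2, 0 or −2. If one equals 2, the other two equal −2. Hence the last double sum is nonpositive. It follows that, for i = 2,3,4, both copies of edge i lead to terminals with label aᵢ.

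Join these six pieces in the triangle pattern 23, 24, 34. All three resulting trails are geodesic.

By (2), the two trails from the terminals r must have left through edge 1. If a piece joins the two copies of edge 1, it has ρ-length zero and may be discarded. Otherwise, both pieces end at terminals. Their labels contain different legs of a₂ and differ from a₂, so they are opposite by (O1). Join them.

The resulting multiflow fits ρ. This proves Proposition A. ∎

## 6. Removing outlets

This section is needed only for non-metric weights. To *release* an outlet is to make it an ordinary inner node. If the result is a state, any solution of it also solves the old state.

**Lemma 7.** Let p be a folder.

1. If a leg m ⊂ p is closer than p to a cell x, then every vertex of x has its gate in m.
2. Consider a chain at p in a down-optimal layer. If it is a cycle, or its two directions share no side, all its outlets can be released. If the directions share a side a, all can be released except possibly one, whose region excludes a.

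*Proof.* (1) By symmetry, let m = [p⁻,a]. Then d_K(a,x⁺) < d_K(p⁺,x⁺). By (F3), the same strict inequality holds with any vertex of x in place of x⁺. Its gate is therefore p⁻ or a.

(2) A cycle can be put entirely at an apex. For a path, fix a vertex-valued downward move outside the chain. Let g₁ and g₂ be the gates of its two neighbours.

Both apexes belong to every region on the chain. Unless g₁ = g₂ is a side, an apex lies on a geodesic from g₁ to g₂, so the region constraints cost nothing. If g₁ = g₂ = a is a side, they increase the minimum of f by 2 when some region excludes a, and otherwise cost nothing. By part (1), a must lie in both directions. ∎

**Lemma 8.** Consider a trail of a fitting multiflow that starts at a terminal r ∈ p, passes through p, and leaves in direction m. Suppose it has worth h and ends in a region R′. Then r ∉ m, and the following hold.

1. If a region R contains p but not r\*, then d(R,R′) = h−2.
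2. If two such trails satisfy d(r₁\*,r₂\*) = 4, then d(R′₁,R′₂) = h₁+h₂−4.

*Proof.* Let z be the position of the last node. The sequence r,p,m,z is geodesic, so r ∉ m.

Let c ∈ R′ be a vertex of z. Its gate g lies in m, by Lemma 7. Both ends of m satisfy d(r,g)+d(g,r\*) = 4. Since d(r,c) ≥ h, every vertex v of p satisfies

d(v,c) = d(v,g)+d(g,c) ≥ h−4+d(v,r\*). (6)

Also, d(p,z′) ≥ h−2 for every z′ ∈ R′.

For part (1), apply (F5) to a single edge with end regions R,R′ and positions p,z. Upward moves fix p and cannot shorten it. By (6), vertex-valued downward moves cannot shorten it either, and these suffice to test down-optimality.

For part (2), apply the same argument to the path with positions z₁,p,z₂, adding the two instances of (6). ∎

**Proposition B.** Every state without markers has a solution.

*Proof.* Use induction on the total number of outlets. The base case is Proposition A. Assume stability, and split all degree-4 nodes at folders.

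*Case 1: there is an inactive outlet.* If one can be released, apply induction. Otherwise, by Lemma 7, choose an outlet w that is the only one on its chain. The chain is at a folder p, and both directions contain a side a outside the region R of w.

For a vertex v of p, let Φ(v) be the minimum change in f over downward moves that put the released node w at v. Then Φ is submodular, Φ(p⁻) = Φ(p⁺) = 0, and Φ ≥ −2. Since release fails, the proof of Lemma 7 gives Φ(a) = −2.

Choose another side r. Submodularity gives Φ(r) ≥ 2. Hence

Φ(v)+2d_K(r,v)−2 ≥ 0 for every v.

We may therefore release w and attach two terminals at r, preserving down-optimality. Solve this state by induction.

The trails from the new terminals follow the two halves of the chain, and both have r\* = a. By Lemma 8(1), deleting their first edges gives trails from w whose worth equals their length. This solves the original state.

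*Case 2: an outlet is at a leg.* By (R1) and (R2), every cell comparable with that leg belongs to its region. Release the outlet and apply induction.

*Case 3: an outlet w is at a vertex o.* Let R be its region, and let δ′ be the cost difference after release. If δ′ ≥ 0, release w.

Otherwise, take a violated π. Then π(w) ∉ R. Returning w to o adds at most 2 rk π(w) to the cost.

Suppose π(w) is a leg, or δ′(π) ≤ −4. Stability then forces all other nodes to be unmoved, and both edges at w to have shortened by rk π(w). Thus one of the following subcases holds.

*Case 3a: some leg ℓ ∋ o is closer than o to both neighbours of w.* Up-optimality gives ℓ ∉ R.

If no folder of R contains ℓ, put r = o. Otherwise, let a be the unique such folder, by (R3), and choose r ∈ a adjacent to o and outside ℓ. In both layers, release w, move it to ℓ, and attach two terminals at r. Each layer's cost rises by 2d(r,o).

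Every cell x comparable with ℓ is at distance d(r,x)−d(r,o) from an element of R, namely o or a. Moving w to that element and using optimality of the old potential shows that the new potential is up-optimal and down-optimal. Solve the new state by induction.

A trail from a new terminal cannot end at another new terminal. Let it have worth h and end at z ∈ R′. Consider the path with positions o,ℓ,z and end regions R,R′. Its length is h−d(r,o).

For any upward or downward move to u,x,z′, we have

d(u,x) ≥ d(r,x)−d(r,o).

For downward moves, this holds because u = o. For upward moves, it follows from ℓ ∉ R, (R2) and (R3). Hence the moved path has length at least h−d(r,o).

By (F5), d(R,R′) = h−d(r,o). Deleting the new edges therefore gives a solution.

*Case 3b: min δ′ = −2, and every violated potential puts w at a folder.* Choose a minimal violated π, and put p = π(w) ∉ R. Release w and apply (C) at w in both layers.

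For each possible choice of r in a layer, split the degree-4 nodes at folders. Consider the chain adjacent to the terminal r, and let m be the direction at its other end.

- If r ∉ m, call the choice *open*. We can choose the direction toward r to share no side with m. Release all outlets on the chain, by Lemma 7. The trail from r must then leave in direction m.
- If r ∈ m, call the choice *blocked*. The trail from r cannot leave the chain geodesically. It ends at an outlet on the chain and has worth 2. That outlet's region contains p but not r.

If some layer has an open choice r₁, use it and choose r₂ = r₁\* in the other layer. Otherwise, choose arbitrarily. Solve the new state by induction. No trail joins two of the four new terminals, since it would not be geodesic under π.

If both choices are blocked, discard the trails from r₁ and r₂. Otherwise, delete their first edges and join them at w. The joined trail is worth 4 less than the two original trails together. This follows from Lemma 8(2) when both choices are open, and from Lemma 8(1) when the second is blocked. In every case, the value falls by 4.

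Finally, consider a trail from one of the new terminals at o, ending at z ∈ R′. The path with positions o,p,z remains optimal when its first node may range over R. Downward moves fix that node. Upward moves fix p and cannot shorten the first edge, by (R2). By (F5), the trail can therefore start at the outlet w with no loss of worth.

Under ρ, the four new edges have total length 4. After their removal, the multiflow fits ρ in the original state. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Take a frame and regions from (F6), and replace capacities by parallel edges.

For a metric, detach each terminal into terminals of degree 1. The optimum is unchanged, since a path through a terminal can be broken there without losing value.

For a general weight, subdivide each edge-end at a terminal s by an outlet with region R_s. Make s an ordinary inner node; its degree is even. A path ending at s can stop at the corresponding outlet. Conversely, contracting the new edges gives a multiflow of the same value in G.

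Next, replace each inner node of degree 2k > 4 by a sorting network on 2k wires. Its inputs are the old edges, its comparators are degree-4 nodes, and its outputs are joined in pairs.

For any permutation φ of the inputs, this gadget can route weight ½ from each i to φ(i). Sort on the way in to reach the output paired with wire φ(i), and return along that wire. Each edge is used twice.

The matrix of traffic through the old node is symmetric and has row sums at most 1. It is dominated by a convex combination of permutation matrices, so the gadget can route it. Contraction gives the converse. Thus the optimum is unchanged, and half-integral flows map back to half-integral flows. Subdivide any loops.

We now have a network N as in §2. Choose an optimal potential ρ, and take two copies of N as layers, with no markers. Proposition B gives an integer multiflow of value 2 cost(ρ) that uses each edge of N at most twice. Halving it gives an optimal half-integral multiflow.

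Part (2) follows by doubling all capacities. ∎

**Proof of Corollary 2.** Attach to each of the six terminals s a new terminal, by an edge whose capacity is the total demand at s. All old nodes now have even total capacity.

Give weight 2 to pairs in the same triangle, and weight 1 to pairs in different triangles. This is the metric of K_{3,3}, whose tight span has dimension two [K98].

The value of any multiflow is at most the total capacity of the new edges. Equality holds exactly when those edges are saturated and every path joins two terminals of the same triangle. Feasibility shows that equality is attainable, so Theorem 1 attains it half-integrally.

In a triangle, the three totals at its terminals determine the three pairwise flow values. These values therefore equal the demands. ∎
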